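\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}

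\title[Unbounded Sobolev orbits]{Unbounded Sobolev orbits for the cubic Schr\"odinger equation on four-dimensional flat tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Solutions of the defocusing cubic Schr\"odinger equation on a rectangular flat torus of dimension four are global and bounded in $H^1$.
For a residual set of side lengths, which contains explicit examples, we show that there are $s>1$ and solutions in $H^s$ whose $H^s$ norm is unbounded.
The initial data of such solutions are dense in the energy space.
This answers Bourgain's question on unbounded orbits for these tori.
\end{abstract}

\maketitle

\section{Introduction}

On the square torus the free Schr\"odinger group has period $2\pi$.
A wave that starts near a point disperses at once, but it refocuses at all times $t\in2\pi\ZZ$.
In dimension four, a cubic nonlinearity changes such a wave at each return by a relative amount comparable to its energy, however high its frequency is.
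We use this recurrence to produce solutions with unbounded Sobolev norms.

Let $\ell\in(0,\infty)^4$. We identify the flat torus with sides $2\pi\ell_i$ with $\TT^4=(\RR/2\pi\ZZ)^4$, equipped with its Haar probability measure and the operator $\Delta=\sum_i\ell_i^{-2}\pa_i^2$. Put
\[
e_k=e^{ik\cdot x},\qquad q(k,k')=\sum_i\ell_i^{-2}k_ik_i',\qquad q(k)=q(k,k),
\]
and $\norm{f}_{H^s}^2=\sum_k(1+q(k))^s|\hat f(k)|^2$. The equation is
\begin{equation}\label{eq:nls}
(i\pa_t+\Delta)u=|u|^2u.
\end{equation}
For each $s\ge1$, data in $H^s$ give a solution in $C(\RR;H^s)$, and the time-$t$ map is continuous on $H^s$.
For $s=1$ this is a theorem of Yue \cite{Yue}, and higher regularity persists by the trilinear estimates of \cite{HTT,KV}.
Mass and energy control the $H^1$ norm.
We call a solution $v$ \emph{tame} if
\[
\sup_{t\ge0}\norm{v(t)}_{H^\sigma}<\infty\quad\text{for every }\sigma.
\]

We say that $\ell$ is \emph{admissible} if for every $p\in\NN$ there are an integer $\rho>p$ and pairwise coprime positive integers $n_1,\dots,n_4$ such that
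\begin{equation}\label{eq:adm}
|\ell_i-n_i/\rho|<\rho^{-p},\qquad i=1,\dots,4.
\end{equation}
The admissible $\ell$ form a dense $G_\delta$ set, and $(1,\theta,1+\theta,2+\theta)$ with $\theta=\sum_{k\ge1}10^{-k!}$ is an example (see Section~\ref{sec:ex}).
From now on $\ell$ is admissible, and $\rho$ tends to infinity along a sequence for which $\ell_i-n_i/\rho=O(\rho^{-\infty})$.

Near a tame solution we look for solutions of the form $u=y+h$, where $y$ is a smooth background and $h$ is a recurrent wave of very high frequency.
For $K_0,B\ge1$ and $1\le T\le\rho^3$, let $\cY$ be the set of $y\in C([0,T];H^8)\cap C^1([0,T];H^6)$ with
\[
\norm{y(t)}_{L^\infty}\le K_0,\qquad \norm{y(t)}_{H^8}+\norm{\pa_ty(t)}_{H^6}\le\rho^B\qquad(0\le t\le T).
\]
A \emph{feedback} is a continuous map $\cF:\cY\to C([0,T];H^8)$ whose image is relatively compact and lies in the closed ball of radius $\rho^{-B}$. It describes the action of the wave on the background, through the equation
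\begin{equation}\label{eq:forced}
(i\pa_t+\Delta)y=|y|^2y+\cF(y).
\end{equation}

The first result says that the wave grows on every background.

\begin{proposition}\label{prop:wave}
For every $B\ge1$ there is $s_0\in(1,5/4)$, depending only on $B$, with the following property.
Let $1<s<s_0$, $K_0\ge1$ and $\delta,R>0$.
For large $\rho$ there are $T\in[1,\rho^3]$ and a feedback $\cF$ such that, whenever $y\in\cY$ solves \eqref{eq:forced}, there is a solution $u\in C([0,T];H^3)$ of \eqref{eq:nls} with
\[
\norm{u(0)-y(0)}_{H^s}\le\delta,\qquad\norm{u(T)-y(T)}_{H^s}\ge R.
\]
\end{proposition}

A tame solution may be exponentially unstable, so a force of size $\rho^{-B}$ cannot be neglected over a time $\rho^3$.
The second result says that it can be compensated by a small change of the initial data.

\begin{proposition}\label{prop:control}
There is an absolute constant $B$ with the following property.
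Let $v$ be tame and $K_0=1+\sup_{t\ge0}\norm{v(t)}_{L^\infty}$.
If $\rho$ is large, then for every $T\in[1,\rho^3]$ and every feedback, \eqref{eq:forced} has a solution $y\in\cY$ with
\[
\norm{y(t)-e^{i\vartheta(t)}v(t)}_{H^{5/4}}\le\rho^{-1}\qquad(0\le t\le T)
\]
for some real function $\vartheta$ with $\vartheta(0)=0$.
\end{proposition}

Together the two propositions give our main result.

\begin{theorem}\label{thm:main}
There is $s_0>1$ such that the following holds for all admissible $\ell$ and all $s\in(1,s_0)$.
\begin{enumerate}[(i)]
\item For every tame $v$ and all $\delta,R>0$ there is a solution $u$ of \eqref{eq:nls} with $\norm{u(0)-v(0)}_{H^s}<\delta$ and $\sup_{t\ge0}\norm{u(t)}_{H^s}>R$.
\item Let $U\subset H^s$ be open and nonempty. Then $U$ contains a trigonometric polynomial whose solution is not tame, or the data whose solution is unbounded in $H^s$ for $t\ge0$ are residual in $U$.
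\end{enumerate}
In particular, there are $\sigma>1$ and a global solution $u\in C(\RR;H^\sigma)$ of \eqref{eq:nls} with
\[
\limsup_{t\to+\infty}\norm{u(t)}_{H^\sigma}=\infty,
\]
and the data for which this holds with some $\sigma>1$ are dense in $H^1$.
\end{theorem}

\begin{proof}
Take $B$ from Proposition~\ref{prop:control} and then $s_0$ from Proposition~\ref{prop:wave}.
Apply Proposition~\ref{prop:wave} with $\delta/2$ and $R+1+\sup_{t\ge0}\norm{v(t)}_{H^s}$, and apply Proposition~\ref{prop:control} to the resulting feedback.
Since solutions in $C([0,T];H^3)$ are unique, this proves (i).

Suppose that all trigonometric polynomials in $U$ have tame solutions.
The set of data in $U$ with $\sup_{t\ge0}\norm{u(t)}_{H^s}>R$ is open, and it is dense in $U$ by (i). Baire's theorem gives (ii).
The last statement follows because a nonempty open subset of $H^1$ meets $H^s$ in a nonempty open set.
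\end{proof}

\begin{remark}
The proof gives no rate of growth and does not decide which alternative in (ii) occurs.
It does not cover square tori or dimension two, where the question was first asked, and the admissible set has measure zero.
Admissibility provides two time scales. On a sublattice the free flow is that of a square torus up to a negligible error, and the wave grows in time $O(\rho^{5/2})$. The approximate period on the full lattice is of order $\rho^6$, which allows us to prescribe a force during the whole growth.
\end{remark}

\subsection*{History}
Bourgain \cite{Bou} asked whether the defocusing cubic equation on a torus has a global solution that is unbounded in some $H^s$, $s>1$.
Kuksin \cite{Kuk} obtained growth for large data.
Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed solutions on $\TT^2$ that go from an arbitrarily small to an arbitrarily large, but finite, $H^s$ norm.
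Guardia and Kaloshin \cite{GK} estimated the time needed.
Giuliani and Guardia \cite{GiGu} treated irrational tori; the use of rational approximations and sublattices appears in their work.

Hani \cite{Hani} observed that unbounded orbits follow by Baire's theorem from instability near sufficiently many solutions, and our deduction of (ii) from (i) is this argument.
For $0<s<1$, he proved such instability near plane waves, and Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} proved it near certain finite-gap tori.
Unbounded orbits are known for modified nonlinearities \cite{Hani}, on the noncompact manifold $\RR\times\TT^2$ \cite{HPTV}, and for the cubic Szeg\H{o} equation \cite{GeGr}.
Energy-supercritical defocusing equations on tori can blow up in finite time \cite{OAI}, which is a different phenomenon.
To our knowledge, no global solution of \eqref{eq:nls} with an unbounded Sobolev norm was known on any compact manifold.

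Our starting point is the method of Doll \cite{Doll} and Doll, Gannot and Wunsch \cite{DGW} for perturbed harmonic oscillators: one factors out the recurrent free propagator, and the perturbation then acts through its integral along the free flow.
We apply this to the self-interaction of the wave, where it leads to the continuous resonant equation of \cite{FGH,BGHS}, and to the background, which acts on fast waves only through a real phase at leading order.
The proof of Proposition~\ref{prop:control} uses multiphase geometric optics as in \cite{CDS}. The idea of generating a force from products of other modes comes from control theory \cite{AS}; here these modes are part of the initial data.

\subsection*{Outline}
Section~\ref{sec:lin} contains the linear estimates.
The recurrent wave is built in Section~\ref{sec:wave} from the finite cascade of \cite{CKSTT}.
In Section~\ref{sec:back} we place it on a background and prove Proposition~\ref{prop:wave}.
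Proposition~\ref{prop:control} is proved in Section~\ref{sec:control}, and Section~\ref{sec:ex} gives examples.
Implicit constants never depend on $\rho$, $T$, $y$ or the feedback, but may depend on the other data.

\section{Linear estimates}\label{sec:lin}

\subsection{A stable linearization}
Write $\norm{f}_{H^\sigma_\Lambda}=\norm{\ang{D/\Lambda}^\sigma f}_{L^2}$.
Let $\Pi_\mu$ be the projection onto the frequencies with $q(k)>\mu^2$, and let $\Pi_\mu^\perp=1-\Pi_\mu$.
For functions $V,W$ on $[0,T]\times\TT^4$, with $V$ real, set
\[
\cL_\mu z=(i\pa_t+\Delta)z-Vz-\Pi_\mu(W\bar z).
\]

\begin{lemma}\label{lem:stable}
Let $\sigma\in\NN$ and $K,T\ge1$. Assume that at all times
\[
\norm{V}_{C^\sigma}+\norm{W}_{C^\sigma}+\sum_j\big(|\h{W}(j)|+|\pa_t\h{W}(j)|\big)\le K,
\]
where $\h{W}$ denotes the spatial Fourier transform, and that $2K^2T\le\mu^2$ and $KT\le\Lambda$. Then, for $0\le t'\le t\le T$,
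\[
\norm{z(t)}_{H^\sigma_\Lambda}\le C_\sigma\Big(\norm{z(t')}_{H^\sigma_\Lambda}+\int_{t'}^t\norm{\cL_\mu z}_{H^\sigma_\Lambda}\Big).
\]
\end{lemma}

\begin{proof}
Define the antilinear operator
\[
\cB z=\sum_{q(j-k)>\mu^2}\frac{\hat W(j)\,\overline{\hat z(k)}}{q(j-k)+q(k)}\,e_{j-k}.
\]
Both $\cB$ and its time derivative $\dot\cB$ have norm at most $K\mu^{-2}\le1/2$ on $L^2$. A computation of Fourier coefficients gives
\[
(i\pa_t+\Delta-V)(z+\cB z)=\cL_\mu z-\cB(i\pa_t+\Delta)z+i\dot\cB z-V\cB z.
\]
The right side is $O(\norm{\cL_\mu z}_{L^2}+K^2\mu^{-2}\norm{z}_{L^2})$ in $L^2$.
Since $V$ is real, Gronwall's inequality proves the case $\sigma=0$.
In general, apply this case to $\Lambda^{-|\alpha|}\pa^\alpha z$ for $|\alpha|\le\sigma$.
The commutators are $O(K\Lambda^{-1}\norm{z}_{H^\sigma_\Lambda})$, and we use Gronwall's inequality again.
\end{proof}

\subsection{Strichartz spaces}
Let $\lambda=\rho^A$, where $A\ge2$ will be fixed in Section~\ref{sec:back}. Put $\nu=\lambda/\rho$ and $H=H^3_\lambda$.
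The group $G=\prod_i(2\pi n_i^{-1}\ZZ/2\pi\ZZ)\subset\TT^4$ has $O(\rho^4)$ elements.
We call a function \emph{invariant} if translations by $G$ preserve it. Equivalently, its frequencies have the form $nk=(n_1k_1,\dots,n_4k_4)$ with $k\in\ZZ^4$. We have
\begin{equation}\label{eq:sublattice}
q(nk,nk')=\rho^2\,k\cdot k'+O(\rho^{-\infty})|k||k'|.
\end{equation}

Choose a real even $\chi\in C_c^\infty((-1,1)^4)$ whose integer translates sum to one, and set
\[
P_c=\tfrac12\big(\chi(D/\lambda-c)+\chi(D/\lambda+c)\big),\qquad c\in\ZZ^4.
\]
These operators sum to the identity, commute with complex conjugation, and have kernels bounded in $L^1$.
For a time interval $I$ of length at most $2\pi$, let
\[
\norm{f}_{L^p_G}=\Big\|\Big(|G|^{-1}\sum_{x'\in G}|f(t,x+x')|^2\Big)^{1/2}\Big\|_{L^p(I\times\TT^4)}.
\]
With $p_0=100/33$, so that $2-6/p_0=1/50$, define
\[
\norm{f}_{S(I)}^2=\sum_c\ang{c}^6\Big(\norm{P_cf}_{L^\infty L^2}+\sum_{p\in\{p_0,4\}}\nu^{6/p-2}\norm{P_cf}_{L^p_G}\Big)^2
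\]
and
\[
\norm{F}_{S'(I)}=\inf_{F=F_1+F_2}\Big\{\norm{F_1}_{L^1H}+\nu^{1/2}\Big(\sum_c\ang{c}^6\norm{P_cF_2}_{L^{4/3}_G}^2\Big)^{1/2}\Big\}.
\]
We write $I_m=[2\pi m,2\pi(m+1)]$.

\begin{lemma}\label{lem:strichartz}
For $t_0\in I$,
\begin{equation}\label{eq:free}
\norm{z}_{S(I)}\lesssim\norm{z(t_0)}_H+\norm{(i\pa_t+\Delta)z}_{S'(I)}.
\end{equation}
If the hypotheses of Lemma~\ref{lem:stable} hold with $\sigma=3$ and $\Lambda=\lambda$, and if $|V|+|W|\lesssim1$, then
\begin{equation}\label{eq:long}
\norm{z}_{S(I_m)}\lesssim\norm{z(0)}_H+\sum_{m'=0}^m\norm{\cL_\mu z}_{S'(I_{m'})}
\end{equation}
for $I_m\subset[0,T]$. Here $I_m$ may be replaced by an initial subinterval on both sides.
\end{lemma}

\begin{proof}
On the square torus, the free solution with data $f$ of frequency $O(\nu)$ has $L^p([0,2\pi]\times\TT^4)$ norm $O(\nu^{2-6/p}\norm{f}_{L^2})$ for every $p>3$; see \cite[Theorem 1.1]{KV}, which rests on \cite{BD}.
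Let $\Delta_0$ be the Laplacian with $\ell_i$ replaced by $n_i/\rho$.
Substituting $(\rho^2t,nx)$ for $(t,x)$ and using periodicity, we get the same bound for $e^{it\Delta_0}f$ if $f$ is invariant with frequencies $O(\lambda)$.
The curve $e^{it(\Delta-\Delta_0)}f$ has variation $O(\rho^{-\infty})\norm{f}_{L^2}$ on $[0,2\pi]$, so the bound holds for $e^{it\Delta}f$ too.
By Galilean invariance it holds whenever $\hat f$ is supported in one cube of side $2\lambda$ and in one coset of $\prod_in_i\ZZ$.

If $f=\sum_\beta f_\beta$ is the decomposition into cosets, then the average of $|f|^2$ over $G$ is $\sum_\beta|f_\beta|^2$. Minkowski's inequality therefore gives
\[
\norm{e^{it\Delta}f}_{L^p_G}\lesssim\nu^{2-6/p}\norm{f}_{L^2}
\]
for all $f$ with spectrum in one such cube. Duality and the Christ--Kiselev lemma \cite{CK}, applied to each $P_cz$, yield \eqref{eq:free}.

For \eqref{eq:long}, consider first zero data and a source $F$ supported in $I_{m'}$.
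Let $\zeta$ be the free Duhamel integral of $F$ on $I_{m'}$. Then $\cL_\mu(z-\zeta)=V\zeta+\Pi_\mu(W\bar\zeta)$ there.
Multiplication by $V$ or $W$ has norm $O(1+K/\lambda)=O(1)$ on $H$.
So \eqref{eq:free} and Lemma~\ref{lem:stable} give $\norm{z(t)}_H\lesssim\norm{F}_{S'(I_{m'})}$, first on $I_{m'}$ and then at all later times.
By superposition, the right side of \eqref{eq:long} bounds $\norm{z}_{L^\infty(I_m;H)}$ in general. Now apply \eqref{eq:free} on $I_m$.
\end{proof}

We call $Z\subset\ZZ^4$ \emph{thin} if it has $O(\lambda^{7/2})$ points in every cube of side $\lambda$.

\begin{lemma}\label{lem:products}
Suppose that $\norm{f_i}_{S(I)}\le1$ for $i=1,2,3$. Then $\norm{f_1f_2f_3}_{S'(I)}\lesssim\rho^4\nu^2$. If two of the factors are invariant, then $\norm{f_1f_2f_3}_{S'(I)}\lesssim\nu^2$. Moreover, for thin $Z$,
\begin{gather*}
\norm{f_1f_2}_{L^1H}\lesssim\rho^4\lambda^{3/4},\qquad
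\norm{f_1f_2f_3}_{L^1H}\lesssim\rho^6\lambda^{13/6},\\
\norm{1_Z(D)(f_1f_2f_3)}_{L^1H}\lesssim\rho^6\lambda^{11/6}.
\end{gather*}
\end{lemma}

\begin{proof}
The function $P_c\prod_iP_{c_i}f_i$ vanishes unless $c=\sum_i\pm c_i+O(1)$, and $\ell^2(\ZZ^4,\ang{c}^6)$ is a convolution algebra.
It is therefore enough to apply H\"older's inequality to the pieces $P_{c_i}f_i$.
The maximum over a $G$-orbit is at most $|G|^{1/2}$ times the quadratic mean, and the two are equal for invariant functions. This gives the bounds in $S'(I)$.

Put $|f|_p^2=\sum_c\ang{c}^6\norm{P_cf}_{L^p(\TT^4)}^2$.
Since $2\le3\le p_0$, the function $t\mapsto|f_i(t)|_3$ has $L^3$ norm $O(\rho^2\lambda^{1/50})$.
Bernstein's inequality gives $|f|_4\lesssim\lambda^{1/3}|f|_3$ and $|f|_6\lesssim\lambda^{2/3}|f|_3$, and counting Fourier coefficients gives $\norm{1_Z(D)f}_H\lesssim\lambda^{7/4}|f|_1$.
The last three bounds follow with the exponents $\frac23+\frac2{50}$, $2+\frac3{50}$ and $\frac74+\frac3{50}$, which are smaller than those stated.
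\end{proof}

\section{The recurrent wave}\label{sec:wave}

\subsection{The resonant equation}
For functions on $\RR^4$ let
\[
\cT(g_1,g_2,g_3)(\xi)=\iint g_1(\xi+\eta)\,\overline{g_2(\xi+\eta+\zeta)}\,g_3(\xi+\zeta)\,\delta(\eta\cdot\zeta)\,d\eta\,d\zeta,
\]
and write $\cT(g)=\cT(g,g,g)$. Up to a constant, this is the integral of the cubic nonlinearity along the free Euclidean flow, written on the Fourier side. We consider
\begin{equation}\label{eq:cr}
i\pa_\tau g=\cT(g)
\end{equation}
in the space $X=L^2(\RR^4,\ang{\xi}^6d\xi)$.

We need the following consequence of \cite[Proposition 2.1 and Theorem 2.2]{CKSTT}. For $s>1$ and any $R_1$, there are a finite set $\Sigma\subset\ZZ^2$, a time $\tau_1>0$, and a nonzero solution of
\begin{equation}\label{eq:discrete}
i\dot r_k=\sum_{\substack{k_1-k_2+k_3=k\\(k_1-k)\cdot(k_3-k)=0}}r_{k_1}\bar r_{k_2}r_{k_3},\qquad k\in\ZZ^2,
\end{equation}
supported in $\Sigma$, with
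\[
\sum_k|k|^{2s}|r_k(\tau_1)|^2>R_1\sum_k|k|^{2s}|r_k(0)|^2.
\]
The resonant system in \cite{CKSTT} differs from \eqref{eq:discrete} only by a phase rotation and complex conjugation.

\begin{lemma}\label{lem:cr}
For $1<s\le3$ and $\delta,R>0$ there is a solution $g\in C^1([0,\tau_0];X)$ of \eqref{eq:cr} with $g(0)\in C_c(\RR^4)$ and
\[
\norm{|\xi|^sg(0)}_{L^2}<\delta,\qquad\norm{|\xi|^sg(\tau_0)}_{L^2}>R.
\]
\end{lemma}

\begin{proof}
Write $\xi=(\xi',\xi'')\in\RR^2\times\RR^2$. Let $\cT_\omega$ be the analogue of $\cT$ on $\RR^2$, with $\delta(\omega+\eta''\cdot\zeta'')$ in place of $\delta(\eta\cdot\zeta)$. Regarding the $g_i$ as functions of $\xi'$ with values in $L^2(\RR^2)$, we have
\begin{equation}\label{eq:split}
\cT(g_1,g_2,g_3)(\xi')=\iint\cT_{\eta'\cdot\zeta'}\big(g_1(\xi'+\eta'),g_2(\xi'+\eta'+\zeta'),g_3(\xi'+\zeta')\big)\,d\eta'd\zeta'.
\end{equation}
The quadrilinear form of $\cT_\omega$ is a constant multiple of $\iint e^{2it\omega}u_1\bar u_2u_3\bar u_4\,dx\,dt$, where the $u_i$ are free solutions on $\RR^2$.
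By the $L^4$ Strichartz estimate, $\cT_\omega$ is bounded on $L^2(\RR^2)$ uniformly in $\omega$.

Let $Y=L^1_{\xi'}L^2_{\xi''}$. By Young's inequality, $\cT$ maps $Y^3$ to $Y$, and it maps to $L^2$ if any one argument is in $L^2$ and the other two are in $Y$.
The kernel of $\cT$ is positive, so we may distribute the weight and obtain
\[
\norm{\cT(g_1,g_2,g_3)}_X\lesssim\sum_i\norm{g_i}_X\prod_{j\ne i}\norm{g_j}_Y.
\]
As $X\subset Y$, equation \eqref{eq:cr} is locally well-posed in $X$, and solutions continue while they are bounded in $Y$.
By continuous dependence and the scaling $g\mapsto cg(c^2\tau)$, it suffices to find solutions in $X$ for which $\norm{|\xi|^sg}_{L^2}$ grows by an arbitrarily large factor.

Let $\psi(\xi'')=e^{-|\xi''|^2/2}$. The substitution $z=\eta''+\zeta''$ gives
\[
\cT_\omega(\psi)(\xi'')=\pi e^{-\omega}\psi(\xi'')\int_{|z|^2>-4\omega}e^{-|\xi''+z|^2}\,dz.
\]
The form $|\xi''|^2/2+|\xi''+z|^2-|z|^2/4$ is positive definite. By dominated convergence, in $L^2(\RR^2)$,
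\begin{equation}\label{eq:gauss}
\lim_{\omega\to0}\cT_\omega(\psi)=\pi^2\psi,\qquad\lim_{|\omega|\to\infty}\cT_\omega(\psi)=0.
\end{equation}

Take $r$ as above and $\tau_0=\tau_1/\pi^2$.
Choose $\chi_0\in C_c^\infty(\RR^2;[0,1])$ equal to one for $|x|\le1$ and to zero for $|x|\ge2$. Define Schwartz functions $b_k(\tau,\cdot)$ by
\[
\int b_k(\tau,\xi')e^{ix\cdot\xi'}d\xi'=\chi_0(x)\,r_k\big(\pi^2\chi_0(x)^2\tau\big).
\]
For each $x$, the right side solves \eqref{eq:discrete} with an extra factor $\pi^2$ in the nonlinearity. For large $L$ set
\[
g_L(\tau,\xi)=L^4\sum_{k\in\Sigma}b_k\big(\tau,L^2(\xi'-Lk)\big)\,\psi(\xi'').
\]
Both $g_L$ and the operator $\cT$ are bounded, uniformly in $L$, for the norm $\norm{\cdot}_*=\norm{\cdot}_Y+L^{-2}\norm{\cdot}_{L^2}$.

Consider the contribution of $k_1,k_2,k_3\in\Sigma$ to \eqref{eq:split}, and put $k=k_1-k_2+k_3$. Substitute
\[
\xi'=Lk+L^{-2}\tilde\xi,\quad\eta'=L(k_1-k)+L^{-2}\tilde\eta,\quad\zeta'=L(k_3-k)+L^{-2}\tilde\zeta.
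\]
For fixed $\tilde\eta,\tilde\zeta$ we have $\eta'\cdot\zeta'=L^2(k_1-k)\cdot(k_3-k)+O(L^{-1})$.
By \eqref{eq:gauss} and dominated convergence, the triples occurring in \eqref{eq:discrete} contribute $\pi^2\psi$ times the corresponding convolution of the $b_{k_i}$, and all other triples contribute zero, up to $o(1)$ in $\norm{\cdot}_*$. Hence
\[
\int_0^{\tau_0}\norm{i\pa_\tau g_L-\cT(g_L)}_*\,d\tau\to0\qquad(L\to\infty).
\]
By Gronwall's inequality, the solution $g$ with data $g_L(0)$ exists on $[0,\tau_0]$ for large $L$, and $\sup_\tau\norm{g-g_L}_*\to0$.
Testing with bounded truncations of the weight $|\xi'/L|^s$ and using Plancherel's theorem, we find
\[
\liminf_{L\to\infty}\frac{\norm{|\xi|^sg(\tau_0)}_{L^2}^2}{\norm{|\xi|^sg(0)}_{L^2}^2}\ge\frac{\pi\sum_k|k|^{2s}|r_k(\tau_1)|^2}{\norm{\chi_0}_{L^2}^2\sum_k|k|^{2s}|r_k(0)|^2}\ge\frac{R_1}4.\qedhere
\]
\end{proof}

\subsection{Passage to the torus}
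Assume that $1<s<1+1/(4A)$, and set
\[
\eps=\nu^2\lambda^{-2s}\in[\rho^{-5/2},\rho^{-2}].
\]

\begin{lemma}\label{lem:seed}
Let $\delta,R>0$. For large $\rho$ there are $T\in2\pi\NN$, with $1\le T\lesssim\eps^{-1}$, and an invariant solution $w\in C([0,T];H^3)$ of \eqref{eq:nls} such that
\begin{enumerate}[(i)]
\item $\norm{w}_{S(I_m)}\lesssim\lambda^{-s}$ for all $I_m\subset[0,T]$;
\item $\norm{w(0)}_{H^s}\le\delta$ and $\norm{w(T)}_{H^s}\ge R+1$;
\item $\norm{1_Z(D)w(t)}_H\lesssim\rho^9\lambda^{-s-1/6}$ for thin $Z$ and $0\le t\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g\in X$ let $Jg=\nu^{-2}\sum_kg^{(k)}e_{nk}$, where $g^{(k)}$ is the mean of $g$ over $\nu^{-1}(k+[0,1]^4)$. Then $\norm{Jg}_H\lesssim\norm{g}_X$, and Riemann sums and density give
\begin{equation}\label{eq:J}
\lambda^{-s}\norm{Jg}_{H^s}\to\norm{|\xi|^sg}_{L^2}\qquad(\rho\to\infty).
\end{equation}
For invariant $f$ put
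\[
\cR_m(f)=\frac1{2\pi\nu^2}\int_{I_m}e^{-it\Delta}\big(|e^{it\Delta}f|^2e^{it\Delta}f\big)\,dt.
\]
By Lemmas~\ref{lem:strichartz} and~\ref{lem:products}, these maps are uniformly Lipschitz on bounded sets of invariant functions in $H$.

We use Heath-Brown's theorem \cite[Theorem 5]{HB} for the form $\eta\cdot\zeta$ in eight variables. It gives a constant $c_*>0$ such that
\begin{equation}\label{eq:HB}
\lim_{\nu\to\infty}\nu^{-6}\sum_{\substack{k,k'\in\ZZ^4\\k\cdot k'=0}}F(k/\nu,k'/\nu)=c_*\iint F(\eta,\zeta)\,\delta(\eta\cdot\zeta)\,d\eta\,d\zeta
\end{equation}
for $F\in C_c^\infty(\RR^8\setminus0)$.
By dyadic summation, $k\cdot k'=0$ has $O(P^6)$ solutions in the ball of radius $P\ge1$.
So \eqref{eq:HB} extends to $F\in C_c(\RR^8)$, uniformly on bounded equicontinuous families with a common compact support.

Let $g\in C_c(\RR^4)$ and $m\le\rho^3$. By \eqref{eq:sublattice}, the time integral in $\cR_m(Jg)$ selects the terms with $k\cdot k'=0$, up to $O(\rho^{-\infty})$. Thus \eqref{eq:HB} gives
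\begin{equation}\label{eq:consistent}
\sup_{m\le\rho^3}\norm{\cR_m(Jg)-c_*J\cT(g)}_H\to0.
\end{equation}
By the Lipschitz bounds and density, \eqref{eq:consistent} holds uniformly on compact subsets of $X$.

Now take $g$ from Lemma~\ref{lem:cr}, with $R+1$ in place of $R$. Let $w(0)=\lambda^{-s}Jg(0)$, and put
\[
f_m=\lambda^se^{-2\pi im\Delta}w(2\pi m),\qquad\tau(m)=2\pi c_*\eps m.
\]
As long as $E_m=\norm{f_m-Jg(\tau(m))}_H\le1$, the contraction principle in $S(I_m)$ gives an invariant solution on $I_m$ satisfying (i).
It differs from the free solution by $O(\eps\lambda^{-s})$ in $S(I_m)$, and therefore
\[
f_{m+1}=f_m-2\pi i\eps\,\cR_m(f_m)+O_H(\eps^2).
\]
Comparing with \eqref{eq:cr} and using \eqref{eq:consistent}, we get $E_{m+1}\le(1+C\eps)E_m+o(\eps)$ while $\tau(m+1)\le\tau_0$.
Hence $E_m=o(1)$ up to the last $m$ with $\tau(m)\le\tau_0$. For this $m$ set $T=2\pi m$. Then (ii) follows from \eqref{eq:J}.

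Since $g(0)\in C_c$, we have $\norm{1_Z(D)w(0)}_H\lesssim\lambda^{-s}\nu^{-2}\lambda^{7/4}$.
By Lemma~\ref{lem:products}, the Duhamel term adds $O(T\rho^6\lambda^{11/6-3s})$. This proves (iii).
\end{proof}

\section{The wave on a background}\label{sec:back}

In this section, the exponent $C$ in $\rho^C$ may change from line to line but depends only on $B$.
We take $A$ large in terms of these exponents and set $s_0=1+1/(4A)$.

\begin{proof}[Proof of Proposition~\ref{prop:wave}]
Take $w$ and $T$ from Lemma~\ref{lem:seed}, so that $T\le\rho^3$ for large $\rho$. Let $\mu=\rho^{2B+2}$. Given $y\in\cY$, consider
\begin{equation}\label{eq:h}
(i\pa_t+\Delta)h=2|y|^2h+\Pi_\mu(y^2\bar h)+2y|h|^2+\bar yh^2+|h|^2h,\qquad h(0)=w(0),
\end{equation}
and define
\[
\cF(y)=\Pi_\mu^\perp(y^2\bar h).
\]
If $y$ solves \eqref{eq:forced}, then $u=y+h$ solves \eqref{eq:nls}.
Put $\varphi(t)=2\int_0^t\norm{y}_{L^2}^2$. We will show that $h$ exists on $[0,T]$ and that
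\begin{equation}\label{eq:close}
\sup_{0\le t\le T}\norm{e^{i\varphi}h-w}_H\lesssim\lambda^{-s-1/10}.
\end{equation}

Set $\tilde h=e^{i\varphi}h$ and $\tilde y=e^{i\varphi}y$. Define $\cL_\mu$ with $V=2|y|^2-2\norm{y}_{L^2}^2$ and $W=\tilde y^2$. Then \eqref{eq:h} becomes
\[
\cL_\mu\tilde h=2\tilde y|\tilde h|^2+\overline{\tilde y}\,\tilde h^2+|\tilde h|^2\tilde h.
\]
The hypotheses of \eqref{eq:long} hold with $K=O(\rho^{2B})$.

The mean of $V$ is zero, so its action on $w$ oscillates rapidly for most frequencies. We remove this action, and that of $W$, by the corrector
\[
w_1=-\sum_{j,k}\frac{\hat V(j)\,\hat w(k)}{q(j+k)-q(k)}\,e_{j+k}-\Pi_\mu\sum_{j,k}\frac{\hat W(j)\,\overline{\hat w(k)}}{q(j-k)+q(k)}\,e_{j-k}.
\]
Both sums are restricted to denominators of modulus greater than $\lambda^{1/2}$.
For each $j$ (nonzero in the first sum), the omitted $k$ form a thin set, uniformly in $j$. Indeed, they lie in a slab of width $O(\lambda^{1/2})$ or in a ball of radius $O(\lambda^{1/4})$.

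For fixed $j$, each sum applies to $w$ a Fourier multiplier $M_j$ of norm at most $\lambda^{-1/2}$. By Lemma~\ref{lem:products},
\begin{equation}\label{eq:Mj}
\norm{(i\pa_t+\Delta)M_jw}_{L^1(I_m;H)}\lesssim\rho^6\lambda^{-1/2+13/6-3s}\le\rho^6\lambda^{-s-1/3}.
\end{equation}
By \eqref{eq:free}, the same bound holds for $\norm{M_jw}_{S(I_m)}$.
Multiplication by $e_j$ has norm $O(\ang{j}^3)$ on $H$ and on $S(I_m)$. The bounds defining $\cY$ give
\[
\sum_j\ang{j}^3\sup_t|\hat V(t,j)|+\sup_t\sum_j\ang{j}^3|\pa_t\hat V(t,j)|\lesssim\rho^C,
\]
and likewise for $W$. Consequently $\norm{w_1}_{S(I_m)}\lesssim\rho^C\lambda^{-s-1/3}$.

Applying $i\pa_t+\Delta$ to $w_1$ produces the retained terms of $Vw+\Pi_\mu(W\bar w)$, terms containing $\pa_tV$ or $\pa_tW$, and terms estimated by \eqref{eq:Mj}.
The omitted terms are bounded by Lemma~\ref{lem:seed}(iii). Thus
\[
\norm{\cL_\mu(w+w_1)-|w|^2w}_{L^1(I_m;H)}\lesssim\rho^C\lambda^{-s-1/6}.
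\]

Let $z=\tilde h-w-w_1$. Suppose that $\norm{z}_{S(I_m)}\le\lambda^{-s-1/10}$ up to some time, where the last interval may be incomplete. We apply Lemma~\ref{lem:products}.
The terms quadratic in $\tilde h$ are $O(\rho^C\lambda^{3/4-2s})$ in $L^1H$.
In $|\tilde h|^2\tilde h-|w|^2w$, the terms linear in $w_1+z$ have two invariant factors, so they are $O(\eps\norm{w_1+z}_{S(I_m)})$ in $S'(I_m)$.
The remaining terms are $O(\rho^C\lambda^{-s-1/5})$. Since $z(0)=-w_1(0)$, estimate \eqref{eq:long} gives
\[
\norm{z}_{S(I_m)}\lesssim\rho^C\lambda^{-s-1/6}+\eps\sum_{m'\le m}\norm{z}_{S(I_{m'})}.
\]
We have $\eps\to0$ and $\eps T\lesssim1$, so the discrete Gronwall inequality yields $\norm{z}_{S(I_m)}\lesssim\rho^C\lambda^{-s-1/6}$.
For large $A$ this improves the assumed bound.
Equation \eqref{eq:h} is locally well-posed in the algebra $H^3$, and a continuity argument proves existence on $[0,T]$ and \eqref{eq:close}.

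As $\norm{f}_{H^s}\lesssim\lambda^s\norm{f}_H$, estimate \eqref{eq:close} and Lemma~\ref{lem:seed}(ii) give the two inequalities of the proposition.
It remains to see that $\cF$ is a feedback.
We have $\norm{\cF(y)(t)}_{H^8}\lesssim\mu^8\lambda^{-1}$, which is less than $\rho^{-B}$ for large $A$.
For fixed $\rho$, the solutions $h$ are bounded in $C([0,T];H^3)\cap C^1([0,T];H^1)$, and they depend continuously on $y$ by Gronwall's inequality.
So $\cF$ is continuous, and its image consists of uniformly Lipschitz functions with values in a fixed finite-dimensional space.
The Arzel\`a--Ascoli theorem completes the proof.
\end{proof}

\section{Control of the background}\label{sec:control}

By Lemma~\ref{lem:stable}, the only part of the linearized equation that can cause rapid growth is the term $\Pi_\mu^\perp(v^2\bar z)$.
We cancel it with the cubic interactions of small oscillating waves, using one triple of waves for each space-time frequency of the required force.

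The notation for auxiliary quantities is local to this section. All exponents $C$ in $\rho^C$ are absolute. We set
\[
\mu=\rho^2,\qquad N=\rho^{A'},\qquad a=N^{-3/2},
\]
where the integer $A'$ is large compared with these exponents.

Let $M=\norm{v}_{L^2}^2$, which is conserved. We replace $v$ by $e^{2iMt}v$, which affects only the function $\vartheta$ in the conclusion. Then
\[
(i\pa_t+\Delta)v=(|v|^2-2M)v,
\]
and all space-time derivatives of $v$ are bounded for $t\ge0$. The linearization at $v$ is
\[
\cL z=(i\pa_t+\Delta)z-Vz-v^2\bar z,
\]
where $V=2|v|^2-2M$ has mean zero.

\subsection{Choice of frequencies}
Put $d_i=\prod_{i'\ne i}n_{i'}^2$ and
\[
b(k,k')=\sum_id_ik_ik_i',\qquad\omega_0=\frac{2\rho^2}{(n_1n_2n_3n_4)^2}\asymp\rho^{-6}.
\]
Then
\begin{equation}\label{eq:b}
2q(k,k')=\omega_0\,b(k,k')+O(\rho^{-\infty})|k||k'|.
\end{equation}
The triples are indexed by $\iota=(j,l)\in\ZZ^4\times\ZZ$ with $q(j)\le\mu^2$ and $|l|\le\rho^{40}$.

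Let $p^0=(1,1,1,1)$. The $d_i$ have no common factor, so there is $r^0_\iota\in\ZZ^4$ of size $O(\rho^C)$ with $b(p^0,r^0_\iota)=l$.
After adding $(d_2,-d_1,0,0)$ if necessary, $r^0_\iota$ and $p^0$ are linearly independent.
For parameters $P_\iota,Q_\iota\in\ZZ^4$ define
\begin{gather*}
R_\iota=b(P_\iota,P_\iota)Q_\iota-b(P_\iota,Q_\iota)P_\iota,\\
\xi_\iota=b(R_\iota,p^0)P_\iota,\qquad\xi'_\iota=-b(P_\iota,r_\iota^0)R_\iota,\\
p_\iota=p^0+N\xi_\iota,\qquad r_\iota=r_\iota^0+N\xi'_\iota.
\end{gather*}
Since $b(P_\iota,R_\iota)=0$, we have $b(\xi_\iota,\xi'_\iota)=0$ and $b(p_\iota,r_\iota)=l$ for all values of the parameters.

The three frequencies of the triple $\iota$ are $j+p_\iota$, $j+r_\iota$ and $j+p_\iota+r_\iota$.
Let $\phi_\iota,\phi'_\iota,\phi''_\iota$ be the corresponding free phases $k\cdot x-q(k)t$. Then
\begin{equation}\label{eq:theta}
\theta_\iota:=\phi_\iota+\phi'_\iota-\phi''_\iota=j\cdot x-q(j)t+\big(l\omega_0+O(\rho^{-\infty})\big)t,
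\end{equation}
provided that the parameters are $O(\rho^C)$.

An \emph{index} is a family $\bn=(\bn_\iota,\bn'_\iota)_\iota$ of pairs of integers, and $|\bn|$ is its $\ell^1$ norm.
It is \emph{characteristic} if it is supported at a single $\iota$, where it equals $(1,0)$, $(0,1)$ or $(1,1)$.
In these cases we set $\phi_\bn=\phi_\iota$, $\phi'_\iota$ or $\phi''_\iota$, respectively. Otherwise we set $\phi_\bn=\sum_\iota(\bn_\iota\phi_\iota+\bn'_\iota\phi'_\iota)$.
In all cases we write $\phi_\bn=k_\bn\cdot x-\omega_\bn t$.

\begin{lemma}\label{lem:generic}
The parameters can be chosen of size $O(\rho^C)$, independently of $N$, so that:
\begin{enumerate}[(i)]
\item $|q(k_\bn,e)|\gtrsim N\rho^{-6}$ for characteristic $\bn$ and $e\in\ZZ^4$ with $0<|e|\le\rho^{41}$;
\item $|\omega_\bn-q(k_\bn)|\gtrsim N^2\rho^{-6}$ for noncharacteristic $\bn$ with $0<|\bn|\le6$.
\end{enumerate}
\end{lemma}

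\begin{proof}
Put $\xi_\bn=\sum_\iota(\bn_\iota\xi_\iota+\bn'_\iota\xi'_\iota)$ and
\[
D_\bn=b(\xi_\bn,\xi_\bn)-\sum_\iota\big(\bn_\iota b(\xi_\iota,\xi_\iota)+\bn'_\iota b(\xi'_\iota,\xi'_\iota)\big).
\]
We regard these as polynomials in the parameters.

First let $\bn$ be characteristic and $e\in\RR^4\setminus0$. Omitting $\iota$, the quantity $b(\xi_\bn,e)$ is equal to
\[
b(P,e)\,b(R,p^0),\qquad-b(P,r^0)\,b(R,e),
\]
or their sum. Each of these is a bilinear form in $(P,R)$ of rank one or two, because $p^0$ and $r^0$ are independent.
As the real parameters vary, $(P,R)$ runs through all $b$-orthogonal pairs with $P\ne0$.
A bilinear form that vanishes on all such pairs is a multiple of $b$, and so has rank zero or four. Hence $b(\xi_\bn,e)\not\equiv0$.

Next suppose that $\bn\ne0$ and $D_\bn\equiv0$. Setting all parameters except those of one $\iota$ equal to zero gives
\[
(\bn_\iota^2-\bn_\iota)\,b(\xi_\iota,\xi_\iota)+(\bn_\iota'^2-\bn'_\iota)\,b(\xi'_\iota,\xi'_\iota)\equiv0.
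\]
Both terms are nonnegative, so all entries of $\bn$ are $0$ or $1$.
If the support of $\bn$ contained two elements $\iota$ and $\kappa$, then keeping only their parameters would give
\[
b(\bn_\iota\xi_\iota+\bn'_\iota\xi'_\iota,\ \bn_\kappa\xi_\kappa+\bn'_\kappa\xi'_\kappa)\equiv0.
\]
This contradicts the previous paragraph. Thus $\bn$ is characteristic.

The product of all $b(\xi_\bn,e)$ from (i) and all $D_\bn$ from (ii) is therefore a nonzero polynomial of degree $O(\rho^C)$.
It is nonzero at some integer point with coordinates $O(\rho^C)$, and there every factor is a nonzero integer. By \eqref{eq:b}, in the respective cases,
\begin{align*}
2q(k_\bn,e)&=\omega_0N\,b(\xi_\bn,e)+O(\rho^C),\\
2\big(q(k_\bn)-\omega_\bn\big)&=\omega_0N^2D_\bn+O(\rho^CN).
\end{align*}
This proves the lemma for large $A'$.
\end{proof}

\subsection{Oscillatory solutions}
For a smooth function $F$ on $[0,T]\times\TT^4$ we write $F=\cO(\epsilon)$ if
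\[
|\pa_{t,x}^\alpha F|\lesssim_\alpha\rho^{C+40|\alpha|}\epsilon\quad\text{for all }\alpha.
\]
This class is preserved by differentiation, by taking the spatial mean, by integration from $0$ to $t$, and by multiplication with $\cO(1)$ functions.
The functions $v$ and $e^{\pm i\theta_\iota}$ are $\cO(1)$.
Let $F^\flat$ be the part of $F$ with spatial frequencies $|e|\le\rho^{41}$. If $F=\cO(1)$, then $F-F^\flat=\cO(N^{-4})$, because each integration by parts in the Fourier coefficients gains a factor $\rho^{-1}$.

An \emph{oscillatory sum} is an expression $\sum_\bn e^{i\phi_\bn}F_\bn$ in which $|\bn|$ is bounded by an absolute constant.
It is $\cO(\epsilon)$ if all amplitudes $F_\bn$ are, and its \emph{slow part} is $F_0$.
Indices add under multiplication and change sign under conjugation; any factors $e^{\pm i\theta_\iota}$ are absorbed in the amplitudes.
For an $\cO(\epsilon)$ sum, each derivative $(N^{-1}\pa_x)^\alpha$ with $|\alpha|\le8$ is uniformly $O(\rho^C\epsilon)$. We also have
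\begin{equation}\label{eq:wkb}
\cL(e^{i\phi_\bn}F)=e^{i\phi_\bn}\big(\omega_\bn-q(k_\bn)+2iq(k_\bn,\nabla)+i\pa_t+\Delta-V\big)F-e^{-i\phi_\bn}v^2\bar F.
\end{equation}

\begin{lemma}\label{lem:solve}
Let $0<|\bn|\le6$ and $F=\cO(1)$. There is an oscillatory sum $z$ with indices $\pm\bn$, depending real-linearly on $F$, such that
\[
\cL z=e^{i\phi_\bn}F+\cO(N^{-4}).
\]
If $\bn$ is noncharacteristic, then $z=\cO(N^{-2})$. If $\bn$ is characteristic, then
\[
z=\beta(t)e^{i\phi_\bn}+\cO(N^{-1}),\qquad\beta(t)=-i\int_0^t\int_{\TT^4}F.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:wkb} and Lemma~\ref{lem:generic}, we have three operations on a source $e^{i\phi_\bn}F$ with $F=\cO(\epsilon)$.
\begin{enumerate}[(a)]
\item If $\bn$ is noncharacteristic, use the amplitude $F/(\omega_\bn-q(k_\bn))=\cO(\epsilon N^{-2})$.
It leaves a source $\cO(\epsilon N^{-1})$ of index $\bn$ and a source $\cO(\epsilon N^{-2})$ of index $-\bn$.
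\item If $\bn$ is characteristic and $F$ has mean zero, use the amplitude
\[
-\sum_{0<|e|\le\rho^{41}}\frac{\hat F(t,e)}{2q(k_\bn,e)}\,e^{ie\cdot x}=\cO(\epsilon N^{-1}).
\]
It leaves sources $\cO(\epsilon N^{-1})$ of indices $\pm\bn$.
\item If $\bn$ is characteristic and $F$ depends only on $t$, use the amplitude $\beta=-i\int_0^tF$.
It leaves $V\beta e^{i\phi_\bn}+v^2\bar\beta e^{-i\phi_\bn}=\cO(\epsilon)$. The first term is of type (b) and the second is of type (a).
\end{enumerate}
So any $\cO(\epsilon)$ source of index $\pm\bn$ can be reduced to $\cO(\epsilon N^{-1})$ by an $\cO(\epsilon)$ correction, and four rounds give the stated error.
For noncharacteristic $\bn$ we begin with two applications of (a), after which the source is $\cO(N^{-2})$.
For characteristic $\bn$, every correction except the first one of type (c) is $\cO(N^{-1})$.
\end{proof}

For a real function $m(t)$ put
\[
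\cE_m(y)=(i\pa_t+\Delta)y-(|y|^2-2M-2m)y.
\]

\begin{lemma}\label{lem:approx}
For complex numbers $\gamma_\iota$ with $|\gamma_\iota|\le1$, there are an oscillatory sum $y_0=v+\cO(a)$ and a real function $m(t)=\cO(a^2)$, both polynomial in $(\gamma,\bar\gamma)$, such that
\[
\cE_m(y_0)=-2a^3\sum_\iota\bar\gamma_\iota e^{i\theta_\iota}+\cO(a^3N^{-1/2}).
\]
\end{lemma}

\begin{proof}
For characteristic $\bn$ put $\gamma_\bn=\gamma_\iota$ if $\phi_\bn=\phi''_\iota$, and $\gamma_\bn=1$ otherwise. Below, sums over $\bn$ run over the characteristic indices.

Let $\Theta_\bn$ be the trigonometric polynomial of mean zero, with frequencies $|e|\le\rho^{41}$, that solves $2q(k_\bn,\nabla)\Theta_\bn=V^\flat$.
Thus $\Theta_\bn$ is a primitive of the truncated potential along the free flow. It is real and $\cO(N^{-1})$. By \eqref{eq:wkb},
\begin{multline*}
\cL\big(\gamma_\bn e^{i\phi_\bn}(1-i\Theta_\bn)\big)=\gamma_\bn e^{i\phi_\bn}\big(V^\flat-V+(\pa_t-i\Delta+iV)\Theta_\bn\big)\\
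-\bar\gamma_\bn e^{-i\phi_\bn}v^2(1+i\Theta_\bn).
\end{multline*}
The first amplitude on the right is $\cO(N^{-1})$. Its mean is zero, since
\[
\int V\Theta_\bn=\int V^\flat\Theta_\bn=\int q(k_\bn,\nabla)\Theta_\bn^2=0.
\]
The second term is noncharacteristic. Lemma~\ref{lem:solve} therefore gives an oscillatory sum without slow part,
\[
c_1=\sum_\bn\gamma_\bn e^{i\phi_\bn}(1-i\Theta_\bn)+\cO(N^{-2}),\qquad\cL c_1=\cO(N^{-4}).
\]

We take $y_0=v+ac_1+a^2c_2+a^3c_3$ and $m=a^2m_2+a^3m_3$. Expanding gives
\[
\cE_m(y_0)=a\cL c_1+a^2(\cL c_2-F_2)+a^3(\cL c_3-F_3)+\cO(a^4),
\]
where
\begin{align*}
F_2&=2v|c_1|^2+\bar vc_1^2-2m_2v,\\
F_3&=4v\operatorname{Re}(\bar c_1c_2)+2\bar vc_1c_2+|c_1|^2c_1-2m_2c_1-2m_3v.
\end{align*}
Choose $m_2=\sum_\bn|\gamma_\bn|^2$. Because $\Theta_\bn$ is real, $|1-i\Theta_\bn|^2=1+\cO(N^{-2})$. Also, two characteristic indices never sum to zero. So the slow part of $F_2$ is $\cO(N^{-2})$.
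Applying Lemma~\ref{lem:solve} to the other terms of $F_2$ defines
\[
c_2=\sum_\bn\beta_\bn(t)e^{i\phi_\bn}+\cO(N^{-1}),\qquad\beta_\bn=\cO(1).
\]

Choose $m_3=2\operatorname{Re}\sum_\bn\bar\gamma_\bn\beta_\bn$. Up to $\cO(N^{-1})$, the slow part of $F_3$ is then that of $|c_1|^2c_1$.
The sum of two characteristic indices is characteristic only if they are $(1,0)$ and $(0,1)$ at the same $\iota$.
So this slow part is $2\sum_\iota\bar\gamma_\iota e^{i\theta_\iota}+\cO(N^{-1})$.
The other terms of $F_3$ have $0<|\bn|\le6$, and Lemma~\ref{lem:solve} defines $c_3=\cO(1)$.
The total error is
\[
\cO(aN^{-4}+a^2N^{-2}+a^3N^{-1}+a^4)=\cO(a^3N^{-1/2}).\qedhere
\]
\end{proof}

\subsection{The fixed point}

\begin{proof}[Proof of Proposition~\ref{prop:control}]
Set $B=10A'$, and let $\cF$ be a feedback.
Let $\cK'$ be the closed convex hull of its image, which is compact in $C([0,T];H^8)$.
Let $\cK$ be the set of functions $g:[0,T]\to\operatorname{ran}\Pi_\mu^\perp$ with
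\[
\norm{g(t)}_{L^2}\le a^3,\qquad\norm{g(t)-g(t')}_{L^2}\le a^3|t-t'|.
\]
This set is convex, and compact in the uniform topology. We construct a continuous map from $\cK\times\cK'$ to itself.

Let $(g,f)\in\cK\times\cK'$. The function $e^{-it\Delta}g(t)$ has Lipschitz constant $O(\rho^4a^3)$.
Since $2\pi/\omega_0\asymp\rho^6$ exceeds $T+1$, linear interpolation extends it to a function of period $2\pi/\omega_0$ with the same bounds.
Write its Fourier series as $\sum_{j,l}g_{j,l}e^{il\omega_0t}e_j$.
By the Cauchy--Schwarz inequality and Parseval's identity, the terms with $|l|>\rho^{40}$ contribute
\[
O(\rho^4a^3\omega_0^{-1}\rho^{-20})=O(\rho^{-10}a^3)
\]
in $L^\infty L^2$. Apply Lemma~\ref{lem:approx} with $\gamma_{(j,l)}=-\bar g_{j,l}/(2a^3)$.
The norms of $L^2$ and $H^8_N$ are comparable on $\operatorname{ran}\Pi_\mu^\perp$. Hence, by \eqref{eq:theta},
\begin{equation}\label{eq:residual}
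\cE_m(y_0)=g+r,\qquad\norm{r}_{L^\infty H^8_N}\lesssim\rho^{-10}a^3.
\end{equation}
Our choice of $B$ also gives $\norm{f}_{L^\infty H^8_N}\lesssim\rho^{-10}a^3$.

Put $\varphi(t)=2\int_0^t(M+m)$, and define $\cL_\mu$ with the present $V$ and with $W=v^2$. Solve
\begin{equation}\label{eq:z}
\cL_\mu z=e^{i\varphi}f-r-2mz+\mathcal N(z),\qquad z(0)=0,
\end{equation}
where
\[
\mathcal N(z)=2(|y_0|^2-|v|^2)z+(y_0^2-v^2)\bar z+2y_0|z|^2+\bar y_0z^2+|z|^2z.
\]
The space $H^8_N$ is an algebra with constant $O(N^2)$. So, as long as $\norm{z}_{H^8_N}\le a^3$,
\[
\norm{\mathcal N(z)-2mz}_{H^8_N}\lesssim\rho^Ca\,\norm{z}_{H^8_N}.
\]
Lemma~\ref{lem:stable} applies with $K=O(1)$ and $\Lambda=N$, and $\rho^CaT\to0$. Thus $z$ exists on $[0,T]$, and
\begin{equation}\label{eq:zbound}
\norm{z}_{L^\infty H^8_N}\lesssim T\rho^{-10}a^3\le\rho^{-7}a^3.
\end{equation}

Define
\[
y=e^{-i\varphi}(y_0+z),\qquad g^+=\Pi_\mu^\perp(v^2\bar z).
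\]
Lemma~\ref{lem:approx}, \eqref{eq:z} and \eqref{eq:zbound} give, at all times,
\begin{gather*}
\norm{e^{i\varphi}y-v}_{L^\infty}+\norm{e^{i\varphi}y-v}_{H^{5/4}}\lesssim\rho^CN^{-1/4},\\
\norm{y}_{H^8}+\norm{\pa_ty}_{H^6}\lesssim\rho^CN^8.
\end{gather*}
For large $A'$ and $\rho$, it follows that $y\in\cY$ and that $y$ satisfies the estimate in the proposition. Moreover,
\[
\norm{\Pi_\mu^\perp(v^2\Delta\bar z)}_{L^2}\lesssim\mu^2\norm{v^2\Delta\bar z}_{H^{-2}}\lesssim\rho^4\norm{z}_{L^2}.
\]
Together with \eqref{eq:z} and \eqref{eq:zbound}, this shows that $g^+$ and $\pa_tg^+$ are $O(\rho^{-3}a^3)$ in $L^\infty L^2$. Hence $g^+\in\cK$.

The finitely many numbers $\gamma_\iota$ depend continuously on $g$, and therefore so do $y_0$, $m$ and $r$.
By Gronwall's inequality and \eqref{eq:z}, the function $z$ depends continuously on $(g,f)$ in $C([0,T];H^8)\cap C^1([0,T];H^6)$.
So the map $(g,f)\mapsto(g^+,\cF(y))$ is continuous, and Schauder's theorem gives a fixed point.

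Since $\cL z=\cL_\mu z-g^+$, equations \eqref{eq:residual} and \eqref{eq:z} imply
\[
\cE_m(y_0+z)=\cE_m(y_0)+\cL z+2mz-\mathcal N(z)=e^{i\varphi}f+g-g^+.
\]
At the fixed point, $g=g^+$ and $f=\cF(y)$. Multiplying by $e^{-i\varphi}$ gives \eqref{eq:forced}.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Generic tori}
For fixed $p$, the set of $\ell$ that satisfy \eqref{eq:adm} for some $\rho>p$ and some pairwise coprime $n_i$ is open.
It contains all points $(n_1,\dots,n_4)/\rho$ with $\rho>p$ and distinct primes $n_i$, and these are dense by the prime number theorem.
The admissible side lengths are therefore a dense $G_\delta$ subset of $(0,\infty)^4$.
In particular, there are tori arbitrarily close to the square one that carry unbounded orbits of arbitrarily small mass and energy.

\subsection{An explicit torus}
Let $\theta=\sum_{k\ge1}10^{-k!}$ and $\ell=(1,\theta,1+\theta,2+\theta)$. For $m\ge2$ put
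\[
\rho=10^{m!},\qquad P=\sum_{k=1}^m10^{m!-k!},\qquad(n_1,\dots,n_4)=(\rho,\,P,\,\rho+P,\,2\rho+P).
\]
Since $P\equiv1\pmod{10}$, the $n_i$ are pairwise coprime. Also $|\ell_i-n_i/\rho|\le2\rho^{-m-1}$, so $\ell$ is admissible.
By Theorem~\ref{thm:main}, the defocusing cubic Schr\"odinger equation on the flat torus with sides
\[
2\pi,\quad2\pi\theta,\quad2\pi(1+\theta),\quad2\pi(2+\theta)
\]
has a global solution in some $H^\sigma$, $\sigma>1$, whose $H^\sigma$ norm is unbounded.

\end{document}
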